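\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[headings]{fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{lemma}{Lemma}[section]
\newtheorem*{liftingtheorem}{Lifting Theorem}
\newtheorem*{basistheorem}{Paramodular Basis Theorem}
\newtheorem*{kerneltheorem}{Kernel Theorem}

\newcommand{\A}{{\mathbb A}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\HH}{{\mathfrak H}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\GSO}{{\rm GSO}}
\newcommand{\GU}{{\rm GU}}
\newcommand{\UU}{{\rm U}}
\newcommand{\GSpin}{{\rm GSpin}}
\newcommand{\PGSp}{{\rm PGSp}}
\newcommand{\SSp}{{\rm Sp}}
\newcommand{\Nm}{{\rm N}}
\newcommand{\Eis}{{\rm Eis}}
\newcommand{\tr}{{\rm tr}}
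\newcommand{\cont}{{\rm cont}}
\newcommand{\val}{{\rm val}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\ab}{|\cdot|}

\begin{document}

\title{An Eichler lifting to Siegel paramodular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a positive definite quadratic space of dimension five over $\Q$ and let $k\geq3$. We define linear maps from algebraic modular forms on $\SO(V)$ to Siegel modular forms of degree two and weight $k$. The kernels are modular forms of singular weight on $\SO(8,2)$ attached to CM newforms of weight three. We express the Fourier coefficients of a lift as finite sums over lattice vectors, show that the maps commute with the Hecke operators, and prove that every paramodular newform of weight $k$ and non-square level that is not a Gritsenko lift is obtained in this way. This realizes the Ihara--Ibukiyama correspondence by a kernel function and extends Eichler's basis theorem to degree two.
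\end{abstract}
\maketitle

\section{Introduction}
Let $\ell$ be a prime, let $\mathcal O$ be a maximal order in the definite quaternion algebra of discriminant $\ell$, and let $I_1,\dots,I_r$ represent its left ideal classes, with right orders $\mathcal O_1,\dots,\mathcal O_r$. To a function $\varphi$ on the classes Eichler attached the weight two modular form
\begin{equation}\label{eichlereq}
\sum_{i=1}^r\frac{\varphi(I_i)}{|\mathcal O_i^\times|}\sum_{x\in I_i}e^{2\pi iz\,\Nm(x)/\Nm(I_i)}.
\end{equation}
This lifting has three basic properties \cite{Ei}. Its Fourier coefficients are finite sums, it commutes with the Hecke operators, and, as $\mathcal O$ varies, it produces every newform in $S_2(\Gamma_0(\ell))$.

Ihara \cite{Ih} asked for an analogue in degree two, where the quaternion algebra is replaced by a compact form of $\PGSp(4)\cong\SO(5)$, and Ibukiyama \cite{Ib} found that the paramodular forms are the right target. As a matching of Hecke eigenvalues the correspondence is now a theorem, by work of van Hoften \cite{H}, R\"osner and Weissauer \cite{RW}, and Dummigan, Pacetti, Rama and Tornar\'ia \cite{DPRT}. These results rest on the trace formula and on the cohomology of Shimura varieties, and they give no formula like \eqref{eichlereq}. Ordinary theta series of quinary lattices have half-integral weight. The known formulas for paramodular eigenforms, such as the Gritsenko lift, the theta lifts of Hilbert and Bianchi forms, and the twisting map of Johnson-Leung and Roberts \cite{JR}, either produce special forms or start from another paramodular form.

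In this paper, we construct a lifting from quinary spaces to Siegel modular forms with all three properties of \eqref{eichlereq}. The statements are collected in Section \ref{mainsec}. The Lifting Theorem gives the Fourier coefficients and the commutation with Hecke operators. It also shows that the twisting map of \cite{JR} corresponds to multiplication by a spinor character on the definite side. The Paramodular Basis Theorem, our main result, shows that every paramodular newform of weight $k\geq3$ and non-square level, other than a Gritsenko lift, is a lift. The kernel depends on an auxiliary CM newform $\tau$ of weight three. We prove that a newform $F$ is a lift as soon as $L(1/2,F\times\tau)\neq0$, and we then prove that such a $\tau$ exists.

As with a theta lift, the kernel involves a choice of local data at finitely many primes. We show that suitable data exist for each newform, but we do not give them in closed form. The Paramodular Basis Theorem uses the endoscopic classification for $\SO(5)$ and its inner forms \cite{A,GT,Is}, and so shares the reliance of those works on the weighted fundamental lemma. The other two theorems do not use it.

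Two earlier works are especially close to ours. Gritsenko and Wang \cite{GW} obtained paramodular forms of weight three by restricting one Borcherds product of singular weight, on a lattice of signature $(8,2)$ with discriminant field $\Q(\sqrt{-7})$. M\"uller and Scheithauer \cite{MS} constructed forms of singular weight on even unimodular lattices as Eisenstein series, and related them to Kneser neighbors. Our kernels arise from the same mechanism, in a signature that has no even unimodular lattice. The use of restrictions of small automorphic representations as kernels appears in Ikeda \cite{Ik} and in the program of Jiang \cite{J}. Our proof of surjectivity combines Furusawa's integral \cite{Fu} with a statement of Siegel--Weil type patterned on Kudla and Rallis \cite{KR}.

\section{Notation}\label{notationsec}
We write $e(z)=e^{2\pi iz}$. For a finite set $S$ of primes, $\Z_S=\Z[1/S]$ and $\Q_S=\prod_{p\in S}\Q_p$. Quadratic forms are denoted by $Q$, with $(u,v)=Q(u+v)-Q(u)-Q(v)$, and $\nu$ is the spinor norm. Parabolic induction is normalized.

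Let $B$ be a positive definite quadratic space over $\Q$. Let $B^{(1)}=\Q\oplus B\oplus\Q$ with $Q(n,v,m)=Q(v)-nm$, let $B^{(2)}$ be the sum of $B^{(1)}$ and a hyperbolic plane with isotropic basis $\epsilon,\epsilon'$, and put $G_B=\SO(B^{(2)})$. The identity component $G_B(\R)^+$ acts, with the usual factor of automorphy $j$, on
$$
\HH_B=\{Z=(-z',\mathfrak z,-z)\in B^{(1)}\otimes\C:\ Q({\rm Im}\,Z)<0,\ {\rm Im}\,z>0\}.
$$
The unipotent radical $U\cong B^{(1)}$ of the stabilizer of $\Q\epsilon$ acts by translations, and $\SO(B^{(1)})$ acts linearly with $j=1$. Let $M_k(B)$ be the space of functions $\Phi(Z,g)$ on $\HH_B\times G_B(\A_f)$, holomorphic in $Z$ and right invariant under a compact open subgroup, such that $\Phi(\gamma Z,\gamma g)=j(\gamma,Z)^k\Phi(Z,g)$ for $\gamma\in G_B(\Q)^+$. We regard these functions also as automorphic forms on $G_B(\A)$. They have expansions
$$
\Phi(Z,g)=\sum_{\lambda=(n,v,m)}c_\Phi(\lambda,g)\,e((\lambda,Z)),\qquad(\lambda,Z)=nz+(v,\mathfrak z)+mz',
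$$
over $n,m\geq0$ with $nm\geq Q(v)$. Let $X$ be the plane spanned by $\epsilon$ and $(1,0,0)$, and $X^*$ the plane spanned by $\epsilon'$ and $(0,0,1)$. The stabilizer $P$ of $X$ has Levi subgroup $\GL(2)\times\SO(B)$ and unipotent radical $N_P$. The constant term of $\Phi$ along $P$ is
$$
\Phi^0(z,g)=\sum_nc_\Phi((n,0,0),g)\,e(nz).
$$

Let $B_0=\Q$ with $Q(t)=t^2$. Then $G=G_{B_0}$ is $\PGSp(4)$, and $M_k=M_k(B_0)$ is the space of Siegel modular forms of degree two, weight $k$ and all levels. We identify $(n,t,m)$ with $T=\left[\begin{smallmatrix}n&t\\t&m\end{smallmatrix}\right]$, so that $(\lambda,Z)=\tr(TZ)$. The space $S_k(\Gamma^{\rm para}(N))$ of \cite{JR} consists of the cusp forms in $M_k$ fixed by the local paramodular groups of level $N$. Let $F$ be a new eigenform in this space, with $k\geq3$, that is not a Gritsenko lift. By \cite{A,GT,S1,S2}, it generates an irreducible representation $\pi$ of $G(\A)$ which occurs with multiplicity one, is generic at all finite places, and has a cuspidal transfer $\Pi$ to $\GL(4)$ of conductor $N$. By \cite{Ca}, $\Pi$ is tempered. We call such an $F$ a \emph{newform of general type}.

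Let $V$ be a positive definite space of dimension five. The space $A_k(V)$ of algebraic modular forms consists of the functions $\varphi(h,x)$ on $\SO(V)(\A_f)\times V$ that are right invariant in $h$ under a compact open subgroup, are homogeneous harmonic polynomials of degree $k-3$ in $x$, and satisfy $\varphi(\gamma h,\gamma x)=\varphi(h,x)$ for $\gamma\in\SO(V)(\Q)$. For odd $p$, a self-dual lattice in $V_p$ identifies the spherical Hecke algebra of $\SO(V)(\Q_p)$ with that of $G(\Q_p)$. We denote both by $\mathcal H_p$.

A \emph{CM datum} is an imaginary quadratic field $E$ together with a character $\mu$ of $\A_E^\times/E^\times\A^\times$ such that $\mu_\infty(z)=(z/\bar z)^{\pm1}$. Let $\eta$ be the quadratic character of $E$ and $\tau$ the automorphic induction of $\mu$. Then $\tau$ is generated by a weight three newform $f_\tau=\sum a_\tau(n)e(nz)$, its central character is $\eta$, and $\tau\cong\tau^\vee\cong\tau\otimes\eta$. A positive definite space $B$ of dimension six is \emph{admissible} if its even Clifford algebra is isomorphic to ${\rm M}_4(E)$. We call $V$ admissible if $V\oplus B_0$ is. The even Clifford algebra of $V$ is a matrix algebra over a definite quaternion algebra, and some multiple of $V$ is admissible exactly when $E$ splits this quaternion algebra. In Section \ref{autsec} we attach to each admissible $B$ a space $\sigma_B$ of functions on $\SO(B)(\Q)\backslash\SO(B)(\A_f)$, spanned by values of theta series.

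Let $S$ contain $2$ and the primes at which $E$ or $\mu$ ramifies, and let $L\subset B$ be a self-dual $\Z_S$-lattice. It determines lattices $L^{(1)}\subset B^{(1)}$ and $L^{(2)}\subset B^{(2)}$. A form on $\SO(B)$ or $G_B$ is \emph{spherical for $(S,L)$} if it is fixed by the stabilizer of $L_p$, respectively $L_p^{(2)}$, for all $p\notin S$. A spherical $\phi\in\sigma_B$ is a function on self-dual $\Z_S$-lattices by the rule $\phi(hL)=\phi(h)$, where $h$ is trivial at $S$. Let $\lambda=(n,v,m)\in L^{(1)}$ be isotropic with $n\neq0$. We write $\cont(\lambda)$ for the largest positive integer prime to $S$ that divides $\lambda$, and put
$$
L_\lambda=\{u-n'v/n:\ (n',u,m')\in L^{(1)}\cap\lambda^\perp\}.
$$
This is a self-dual $\Z_S$-lattice in $B\cong\lambda^\perp/\Q\lambda$, a Kneser neighbor of $L$.

\section{Main results}\label{mainsec}
Fix a CM datum. For each admissible $B$, the Kernel Theorem below provides a space $\mathcal K_B\subset M_3(B)$. Let $B=V\oplus B_0$, $\Theta\in\mathcal K_B$ and $\varphi\in A_k(V)$. We define the lift of $\varphi$ by
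\begin{equation}\label{liftdef}
\mathcal E_\Theta(\varphi)(Z,g)=\sum_Te(\tr(TZ))\int\limits_{\SO(V)(\Q)\backslash\SO(V)(\A_f)}\eta(\nu(h))\sum_{x\in V}\varphi(h,x)\,c_\Theta((n,x+t,m),hg)\,dh.
\end{equation}
Choose $S$ and a self-dual $\Z_S$-lattice $\Lambda\subset V$ so that $\Theta$ is spherical for $(S,\Lambda\oplus\Z_S)$, and so that $\varphi$, $\Theta$ and $\eta\circ\nu$ are fixed by a compact open subgroup $C=C_S\prod_{p\notin S}\SO(\Lambda_p)$. By weak approximation, $\SO(V)(\Q)\backslash\SO(V)(\A_f)/C$ has representatives $h_1,\dots,h_r$ that are trivial at $S$. Put $\Lambda_i=h_i\Lambda$ and $\Gamma_i=\SO(V)(\Q)\cap h_iCh_i^{-1}$.

\begin{liftingtheorem}
Let $k\geq3$. The function $\mathcal E_\Theta(\varphi)$ lies in $M_k$, and it is a cusp form if $k>3$.
\begin{enumerate}
\item Let $T=\left[\begin{smallmatrix}n&t\\t&m\end{smallmatrix}\right]$ be positive definite. The $T$-th Fourier coefficient of $\mathcal E_\Theta(\varphi)(Z,1)$ is zero unless $n,t,m\in\Z_S$, and it is then the finite sum
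\begin{equation}\label{coefeq}
\vol(C)\sum_{i=1}^r\frac{\eta(\nu(h_i))}{|\Gamma_i|}\sum_{\substack{x\in\Lambda_i\\Q(x)=\det T}}\varphi(h_i,x)\,a_\tau(\cont(\lambda))\,w_\Theta(n,x+t)\big((\Lambda_i\oplus\Z_S)_\lambda\big).
\end{equation}
Here $\lambda=(n,x+t,m)\in(\Lambda_i\oplus\Z_S)^{(1)}$, and $w_\Theta$ is the locally constant function in the Kernel Theorem.
\item For $p\notin S$ and $\mathsf T\in\mathcal H_p$ we have $\mathsf T\,\mathcal E_\Theta(\varphi)=\mathcal E_\Theta(\mathsf T\varphi)$.
\item Suppose that $\mathcal E_\Theta(\varphi)\in S_k(\Gamma^{\rm para}(N))$. Let $\chi$ be the quadratic character of odd prime conductor $p\nmid N$, and let $\mathcal T_\chi$ be the twisting map of \cite{JR}. Then $\mathcal T_\chi(\mathcal E_\Theta(\varphi))=\mathcal E_{\Theta'}((\chi\circ\nu)\varphi)$ for a kernel $\Theta'$ attached to $(E,\mu\cdot\chi\circ\Nm)$.
\end{enumerate}
\end{liftingtheorem}

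\noindent We prove the Lifting Theorem in Section \ref{liftingsec}.

The next theorem shows that these lifts exhaust the newforms of general type and non-square level.

\begin{basistheorem}
Let $k\geq3$, and let $F\in S_k(\Gamma^{\rm para}(N))$ be a newform of general type, with transfer $\Pi$.
\begin{enumerate}
\item Let $(E,\mu)$ be a CM datum with $L(1/2,\Pi\times\tau)\neq0$. Then
$$
F=\mathcal E_\Theta(\varphi)
$$
for some admissible $V$, some $\Theta\in\mathcal K_{V\oplus B_0}$, and some $\varphi\in A_k(V)$ having the Hecke eigenvalues of $F$ at almost all primes.
\item Let $\ell$ be a prime with $\val_\ell(N)$ odd. Then such a CM datum exists, and it can be chosen so that $\ell$ is the only prime at which $\SO(V)$ is not split. If $N$ is square-free, then $\varphi$ may be taken to be any nonzero element of $A_k(V)$ having the Hecke eigenvalues of $F$ at almost all primes.
\end{enumerate}
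\end{basistheorem}

\noindent We prove the Paramodular Basis Theorem in Section \ref{basissec}.

Both theorems rest on the following description of the kernels. The space $\mathcal K_B$ is defined in Section \ref{autsec} as a space of residues of Eisenstein series.

\begin{kerneltheorem}
Let $B$ be admissible. Then $\mathcal K_B$ is a $G_B(\A_f)$-stable subspace of $M_3(B)$, and $c_\Theta(\lambda,g)=0$ for $\Theta\in\mathcal K_B$ unless $\lambda$ is isotropic and nonzero. Fix $(S,L)$ as in Section \ref{notationsec}.
\begin{enumerate}
\item For every spherical $\phi\in\sigma_B$ there is a spherical $\Theta\in\mathcal K_B$ with $\Theta^0(z,h)=f_\tau(z)\phi(h)$ for $h\in\SO(B)(\A_f)$.
\item For every spherical $\Theta\in\mathcal K_B$ there is a locally constant function $w_\Theta$ from $\Q_S^\times\times(B\otimes\Q_S)$ to the spherical vectors of $\sigma_B$, with each $w_\Theta(n,\cdot)$ compactly supported, such that
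\begin{equation}\label{kerneleq}
c_\Theta(\lambda,h)=a_\tau(\cont(\lambda))\,w_\Theta(n,v)\big((hL)_\lambda\big)
\end{equation}
for all $h\in\SO(B)(\A_f)$ trivial at $S$ and all isotropic $\lambda=(n,v,m)\in(hL)^{(1)}$ with $n>0$. The coefficient is zero if $\lambda\notin(hL)^{(1)}$. Every compactly supported locally constant function occurs as a $w_\Theta$.
\item For $p\notin S$, a spherical $\Theta$ generates under $G_B(\Q_p)$ a finite direct sum of irreducible spherical representations. If $p$ splits in $E$, each is a subquotient of a representation induced from an unramified character of the stabilizer of a maximal isotropic subspace. If $p$ is inert, each is the spherical subquotient of $\ab^2\times\eta\ab^2\times\ab\times\eta\ab\rtimes1$.
\end{enumerate}
\end{kerneltheorem}

\noindent We prove the Kernel Theorem in Section \ref{kernelsec}.

\section{Automorphic forms}\label{autsec}
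We first define $\sigma_B$. Let $B$ be admissible, and write its even Clifford algebra as ${\rm End}_E(\mathcal Y)$ with $\dim_E\mathcal Y=4$. The main involution is the adjoint for a definite hermitian form on $\mathcal Y$. The group $\GSpin(B)$ lies in $\GU(\mathcal Y)$, and its elements have multiplier $\nu(g)$ and determinant $\nu(g)^2$. Choose a nontrivial character $\psi$ of $\A/\Q$, a nonzero $\delta\in E$ of trace zero, and a unitary Hecke character $\xi$ of $E$ extending $\eta$. These determine a Weil representation $\omega$ of $\UU(\mathcal Y)(\A)$ and theta functions $\theta_\Psi$ for $\Psi\in\omega$. We take $\Psi_\infty$ to be the Gaussian. It is fixed by ${\rm SU}(4)$, and a scalar $u$ acts on it by $\xi_\infty(u)^2u^{\pm2}$, the sign depending on $\delta$. Put $\alpha=\mu\xi^2$, and choose $\delta$ so that this character is $\alpha_\infty(u)$. Let $E^1$ be the norm one torus, and define
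$$
\phi_\Psi(\gamma zu)=\alpha(z)\int_{E^1(\Q)\backslash E^1(\A)}\theta_\Psi(u'u)\,\alpha(u')^{-1}\,du'
$$
for $\gamma\in\GU(\mathcal Y)(\Q)$, $z\in\A_E^\times$ and $u\in\UU(\mathcal Y)(\A)$. This is well defined by the Hasse norm theorem. These products form the kernel of $\eta\circ\nu$, and we extend $\phi_\Psi$ by zero to $\GU(\mathcal Y)(\A)$. Since $\alpha$ is trivial on $\A^\times$, the restrictions to $\GSpin(B)(\A)$ of the $\GU(\mathcal Y)(\A_f)$-translates of $\phi_\Psi$ are functions on $\SO(B)(\Q)\backslash\SO(B)(\A_f)$. We let $\sigma_B$ be their span, over all the choices made above. A similitude $B\to B'$ then carries $\sigma_B$ to $\sigma_{B'}$.

\begin{lemma}\label{sigmalemma}
Let $p$ be odd and unramified for $E$ and $\mu$. Every irreducible constituent of $\sigma_B$ under $\SO(B)(\Q_p)$ is a subquotient of $\mu_\p\ab\times\mu_\p\times\mu_\p\ab^{-1}$ for some $\p\mid p$ if $p$ splits in $E$, and of $\ab\times\eta\ab\rtimes1$ if $p$ is inert.
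\end{lemma}
\begin{proof}
Conjugation by $\GU(\mathcal Y)$ preserves cuspidal supports, so it suffices to consider the $\alpha$-coinvariants $\omega_\alpha$ of $\omega_p$.

If $p$ splits, $\GL(4,\Q_p)$ acts on $\omega_p=\mathcal S(\Q_p^4)$ by $\xi_\p(\det g)|\det g|^{1/2}\Psi(vg)$. Hence $\omega_\alpha$ is the space of functions on $\Q_p^4-\{0\}$ with $\Psi(av)=\mu_\p(a)^2|a|^{-2}\Psi(v)$, and $g\in\GSpin(B)(\Q_p)$ acts by $\mu_\p(\nu(g))^{-1}|\nu(g)|\Psi(vg)$. The stabilizer of a line $\Q_pv$ is the stabilizer of a maximal isotropic subspace of $B_p$. If $vg=av$, then the determinant of $g$ on this subspace is $(a^2/\nu(g))^{\pm1}$. Thus $\omega_\alpha$ is induced from the character $\mu_\p^{\pm1}\circ\det$ of $\GL(3)$.

If $p$ is inert, then $\mu_p=1$ and $\omega_\alpha$ is irreducible. In the Schr\"odinger model attached to an isotropic plane of $\mathcal Y_p$, the functional $\Psi\mapsto\Psi(0)$ factors through $\omega_\alpha$. The stabilizer of the plane is the stabilizer of an isotropic line in $B_p$. An element of it with $\eta(\nu(g))=1$ and eigenvalue $a$ on the line multiplies the functional by $\eta(a)|a|$. So $\omega_\alpha$ embeds in $\eta\ab^{-1}\rtimes1_{\SO(4)}$ as a representation of the kernel of $\eta\circ\nu$. This representation has the asserted cuspidal support, which is stable under twisting by $\eta\circ\nu$.
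\end{proof}

Next let $B$ have dimension $b\in\{2,6\}$, and let $\sigma$ be a translation invariant space of smooth functions on $\SO(B)(\Q)\backslash\SO(B)(\A_f)$. Let $I_B(\sigma,s)$ be the space of vectors of scalar weight three in the representation of $G_B(\A)$ induced from $\tau|\det|^s\otimes\sigma$ on $P(\A)$. This weight occurs once at infinity, so $I_B(\sigma,s)$ is the corresponding induced representation of $G_B(\A_f)$. The modulus character of $P$ is $|\det|^{b+1}$, and $\left[\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right]\in\GL(2,\R)^+$ has $j=(cz+d)/\det$. It follows that $I_B(\sigma,1-b/2)$ consists of the holomorphic functions of $(z,g)$, of weight three, that have the form of a constant term $\Phi^0$ with values in $\tau\otimes\sigma$.

For a section $f$ of $I_B(\sigma,s)$ let $\Eis(f,s)$ be the Eisenstein series. We use the following facts from Langlands' theory \cite[IV]{MW}, which hold for cuspidal $\sigma$ on an orthogonal group of any signature. The constant term along $P$ is $f+M(s)f$, and $\Eis(M(s)f,-s)=\Eis(f,s)$. Both $M(s)$ and $\Eis(f,s)$ are holomorphic at $s=0$, and $M(0)^2=1$. The poles with ${\rm Re}\,s>0$ are simple and have square-integrable residues. For irreducible $\sigma$, the places outside $S$ at which $f$ is spherical contribute to $M(s)f$ the factor
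\begin{equation}\label{gkeq}
\frac{L^S(s,\tau\times\sigma)\,L^S(2s,\eta)}{L^S(s+1,\tau\times\sigma)\,L^S(2s+1,\eta)}.
\end{equation}
For admissible $B$ we define $\mathcal K_B$ to be the space of residues at $s=2$ of the series $\Eis(f,s)$, where $f$ is a holomorphic section of $I_B(\sigma_B,s)$.

Finally we need two differential operators.

\begin{lemma}\label{harmoniclemma}
Let $\Theta\in M_3(V\oplus B_0)$, and let $\mathsf p$ be a homogeneous harmonic polynomial of degree $k-3$ on $V$. Then
$$
D_{\mathsf p}\Theta(Z,g)=\sum_T\sum_{x\in V}\mathsf p(x)\,c_\Theta((n,x+t,m),g)\,e(\tr(TZ))
$$
lies in $M_k$.
\end{lemma}
\begin{proof}
View $\Theta$ as a function of degree $-3$ on the affine cone over $\HH_{V\oplus B_0}$. The $V$-component gives normal coordinates to the cone over $\HH_{B_0}$ that are $G(\R)$-invariant and of degree one. The $\SO(V)(\R)$-isotypic part of $\Theta$ for the harmonic polynomials of degree $k-3$ vanishes to order at least $k-3$ in these coordinates. Its Taylor coefficients of that order therefore have degree $-k$ and transform as modular forms. One of them is the restriction of $\mathsf p(\partial/\partial\mathfrak z)\Theta$, which is a nonzero multiple of $D_{\mathsf p}\Theta$.
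\end{proof}

Let $K=\Q(x_0)$ with $x_0^2=-d$ and $d>0$ square-free. Regard $K$ as a quadratic space containing $B_0$ by means of the norm. Let $\mathcal C(r,y)=y^{(k-3)/2}C^{3/2}_{k-3}(r\sqrt{d/y})$, where $C^{3/2}_{k-3}$ is the Gegenbauer polynomial. The operator
\begin{equation}\label{Deq}
D\Phi(Z,g)=\sum_T\sum_{r\in\Q}\mathcal C(r,\det T)\,c_\Phi((n,t+rx_0,m),g)\,e(\tr(TZ))
\end{equation}
is the covariant holomorphic differential operator from weight $3$ on $\SO(4,2)$ to weight $k$ on $\SO(3,2)$; see \cite{KP}. So it maps $M_3(K)$ to $M_k$. If $K\subset V\oplus B_0$ and $r(x)$ is the coordinate of $x\in V$ along $x_0$, then $\mathsf p(x)=\mathcal C(r(x),Q(x))$ is a zonal harmonic. Consequently, if $\Theta$ has only isotropic Fourier coefficients, then
\begin{equation}\label{Dcompat}
D(\Theta|_{G_K})=D_{\mathsf p}\Theta.
\end{equation}

\section{Proof of the Lifting Theorem}\label{liftingsec}
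\begin{lemma}\label{heckelemma}
Let $\Theta\in\mathcal K_{V\oplus B_0}$ be spherical for $(S,\Lambda\oplus\Z_S)$, let $p\notin S$, and let $\mathsf T\in\mathcal H_p$. Then $\mathsf T$ acting through $G(\Q_p)$ and $(\eta\circ\nu)\mathsf T$ acting through $\SO(V)(\Q_p)$ have the same effect on $\Theta$.
\end{lemma}
\begin{proof}
It suffices to prove the identity for the spherical vector in each representation in part (3) of the Kernel Theorem. Put $W=B_0^{(2)}$, so that $G_{V\oplus B_0}=\SO(V\oplus W)$. Recall that $\mathsf T(g^{-1})=\mathsf T(g)$.

Suppose that $p$ splits in $E$. We argue as in the doubling method. There is an anti-isometry from $\Lambda_p$ to the standard lattice of $W_p$, which we use to identify $\SO(V)(\Q_p)$ with $G(\Q_p)$. Its graph is a maximal isotropic subspace, and after a change of sign it lies in either prescribed family. Let $f$ be the spherical vector in a representation induced from an unramified character of its stabilizer. The orbit of the graph under $G(\Q_p)\times G(\Q_p)$ is dense in its family, so it is enough to check the identity on this subgroup. There $f(h_1,h_2)=f_1(h_1^{-1}h_2)$, where $f_1$ is bi-invariant under $G(\Z_p)$. The identity becomes $\mathsf T*f_1=f_1*\mathsf T$, which holds because $\mathcal H_p$ is commutative. It passes to the spherical subquotient.

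Suppose that $p$ is inert. Let $\omega_V$ and $\omega_W$ be the Weil representations for the dual pairs of ${\rm O}(V_p)$ and ${\rm O}(W_p)$ with ${\rm Mp}(4,\Q_p)$, with lattice vectors $\Psi_V$ and $\Psi_W$. We use the unramified theta correspondence \cite{Ku}, \cite[Ch.~5]{MVW}. The lift of the trivial representation of $\SSp(4,\Q_p)$ to ${\rm O}(V_p\oplus W_p)$ is the spherical subquotient of $\ab^2\times\eta\ab^2\times\ab\times\eta\ab\rtimes1$. It is a quotient of the $\SSp(4,\Q_p)$-coinvariants of $\omega_V\otimes\omega_W$, and its spherical vector is the image of $\Psi_V\otimes\Psi_W$. On $\Psi_V$, each element of $\mathcal H_p$ acts as an element of the spherical Hecke algebra of ${\rm Mp}(4,\Q_p)$. The resulting isomorphism of Hecke algebras matches Satake parameters up to the twist by the Hilbert symbol $(\cdot,\det V)$. The same holds for $W$. In the coinvariants we may move a metaplectic Hecke operator from one factor to the other. This replaces representations by their contragredients, which twists their parameters by $(\cdot,-1)$. The total twist is $(\cdot,-\det V\det W)=\eta_p$.
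\end{proof}

\begin{proof}[Proof of the Lifting Theorem]
The integral \eqref{liftdef} equals
$$
\vol(C)\sum_{i=1}^r\frac{\eta(\nu(h_i))}{|\Gamma_i|}\,D_{\varphi(h_i,\cdot)}(h_i\Theta),
$$
so it lies in $M_k$ by Lemma \ref{harmoniclemma}. Only vectors $x$ with $Q(x)=\det T$ contribute. If $\det T=0$ then $x=0$, so the lift is cuspidal when $k>3$. Substituting \eqref{kerneleq} gives \eqref{coefeq}. The sum is finite because $w_\Theta(n,\cdot)$ has compact support and $V$ is definite. For (2), move $\mathsf T$ from $\varphi$ to $\Theta$ in \eqref{liftdef}. It becomes $(\eta\circ\nu)\mathsf T$, and Lemma \ref{heckelemma} applies.

For (3), recall from \cite{JR} that $\mathcal T_\chi$ is a linear combination $T_\chi$ of right translations at $p$, followed in our normalization by multiplication by $\chi\circ\nu$. By their definitions, multiplication by $\chi\circ\nu$ carries $\sigma_B$ and $\mathcal K_B$ for $\mu$ to the same spaces for $\mu\cdot\chi\circ\Nm$. So we may take $\Theta'=(\chi\circ\nu)T_\chi\Theta$.
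\end{proof}

\section{Proof of the Paramodular Basis Theorem}\label{basissec}
Let $F$, $\pi$ and $\Pi$ be as in the theorem. The idea is to restrict the kernels to $G$ in two steps, through a group $G_K$ of signature $(4,2)$. On $G_K$ the restrictions span certain Eisenstein series, and the pairing of these series with $\pi$ is a central $L$-value. We state five lemmas, which are proved in Section \ref{lemmasec}, and deduce the theorem from them.

In the first four lemmas the CM datum is fixed, and $S_0$ is the set of primes that divide $2N$ or are ramified for $E$ or $\mu$. Given a second imaginary quadratic field $K$, we call a prime \emph{doubly inert} if it is inert in both $E$ and $K$. We identify $\SO(K)$ with $K^\times/\Q^\times$. Bessel periods are defined as in \cite{FM}.

\begin{lemma}\label{bessellemma}
There are an imaginary quadratic field $K$ in which all primes of $S_0$ split, and a character $\beta$ of $\A_K^\times/K^\times\A^\times$, trivial at infinity and at all doubly inert primes, such that $\pi$ has a nonzero $(K,\beta)$-Bessel period.
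\end{lemma}

Fix such $K$ and $\beta$. Note that $K\neq E$ and that $\beta$ has finite order.

\begin{lemma}\label{toriclemma}
There are an admissible $B\supset K$, a pair $(S,L)$, and a spherical $\phi\in\sigma_B$ with
$$
\int_{\SO(K)(\Q)\backslash\SO(K)(\A_f)}\phi(t)\beta(t)^{-1}\,dt\neq0,
$$
such that $L$ contains the integers of $K$, and $S$ contains $S_0$ and the primes ramified for $K$ or $\beta$, but no doubly inert prime.
\end{lemma}

Fix this $S$. Write $I=I_K(\beta,0)=\otimes_pI_p$ and $I_S=\otimes_{p\in S}I_p$. For $f\in I_S$ put $\Eis(f)=\Eis(f\otimes f^S,0)\in M_3(K)$, where $f^S$ is the spherical vector. Let $\mathcal R\subset M_3(K)$ be the span of the restrictions to $G_K$ of the spaces $\mathcal K_B$, for all admissible $B\supset K$.

\begin{lemma}\label{swlemma}
We have $\Eis(f)\in\mathcal R$ for every $f\in I_S$.
\end{lemma}

\begin{lemma}\label{furusawalemma}
If $L(1/2,\Pi\times\tau)\neq0$, then $D\,\Eis(f)$ is not orthogonal to $\pi$ for some $f\in I_S$.
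\end{lemma}

\begin{lemma}\label{cmlemma}
If $\val_\ell(N)$ is odd, then there is a CM datum with $L(1/2,\Pi\times\tau)\neq0$ such that every prime $p\neq\ell$ dividing $N$ splits in $E$.
\end{lemma}

\begin{proof}[Proof of the Paramodular Basis Theorem]
To prove (1), combine Lemmas \ref{swlemma} and \ref{furusawalemma} with \eqref{Dcompat}. We obtain an admissible $B=V\oplus B_0$, a kernel $\Theta_1\in\mathcal K_B$ and a harmonic polynomial $\mathsf p$ such that $D_{\mathsf p}\Theta_1$ is not orthogonal to $\pi$. For small $C$, the form
$$
\varphi(h,x)=\eta(\nu(h))\sum_{\gamma\in\SO(V)(\Q)}1_C(\gamma h)\,\mathsf p(\gamma x)
$$
has lift $\vol(C)D_{\mathsf p}\Theta_1$. As $A_k(V)$ is a direct sum of irreducible representations, we may replace $\varphi$ by a vector in one of them whose lift is still not orthogonal to $\pi$. By part (2) of the Lifting Theorem, $\varphi$ has the Hecke eigenvalues of $F$ at almost all primes. So does every element of the space $\{\mathcal E_\Theta(\varphi):\Theta\in\mathcal K_B\}$, which is stable under $G(\A_f)$.

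This space consists of cusp forms. We know this for $k>3$. For $k=3$ a nonzero constant term would lie in the representation induced from $\tau|\det|^{1/2}$, whose Satake parameters are not tempered. Since the space is not orthogonal to $\pi$, and $\pi$ has multiplicity one, it contains $F$.

To prove (2), take the datum of Lemma \ref{cmlemma} and apply (1). By \cite{Is}, the local components of the representation generated by $\varphi$ lie in the $L$-packets attached to $\Pi$. For $p\nmid N$ the parameter of $\Pi_p$ factors through a torus, so its packet on the non-split form of $\SO(5)$ is empty. Hence $\SO(V)$ splits at $p$. It also splits at the primes $p\neq\ell$ dividing $N$, because these split in $E$ and $V$ is admissible. A definite quaternion algebra ramifies at an odd number of primes, so $\ell$ is the one non-split prime.

If $N$ is square-free, each local parameter has component group of order at most two, so each local packet on $\SO(V)$ has one element. By \cite{Is}, the forms in $A_k(V)$ with the eigenvalues of $F$ then make up one irreducible representation. The space $\{\mathcal E_\Theta(\varphi):\Theta\in\mathcal K_B\}$ does not change when $\varphi$ is translated by $\SO(V)(\A_f)$. It is therefore the same for all nonzero $\varphi$ in this representation.
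\end{proof}

\section{Proof of the Kernel Theorem}\label{kernelsec}
\begin{proof}[Proof of the Kernel Theorem]
A residue $\Theta$ is square-integrable and has scalar weight three. Its infinitesimal character is that of $I_B(\sigma_B,-2)$, whose vectors are holomorphic. Let $X_i$ be an orthonormal basis of the raising operators. On vectors of a given scalar weight, the Casimir operator is a constant plus a nonzero multiple of $\sum X_i\bar X_i$. Hence $\sum X_i\bar X_i\Theta=0$, and pairing with $\Theta$ gives $\bar X_i\Theta=0$ for all $i$. So $\Theta\in M_3(B)$.

Since $\dim B=6$, the theta components of the Fourier--Jacobi coefficients of $\Theta$ have weight zero and are constant. Thus only isotropic $\lambda$ occur. The constant term $\Theta^0={\rm Res}_{s=2}M(s)f$ lies in $I_B(\sigma_B,-2)$. As $\tau$ is cuspidal, $c_\Theta(0,g)=0$.

To prove (1), we may assume that $\phi$ lies in an irreducible constituent $\sigma$ of $\sigma_B$. By Lemma \ref{sigmalemma}, $L^S(s,\tau\times\sigma)=\prod_{i=-1}^1L^S(s+i,\tau\times\tau)$. So \eqref{gkeq} equals
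$$
\frac{L^S(s-1,\tau\times\tau)\,L^S(2s,\eta)}{L^S(s+2,\tau\times\tau)\,L^S(2s+1,\eta)},
$$
which has a simple pole at $s=2$ because $\tau$ is self-dual. Take $f$ spherical outside $S$. At $S$ take it to be supported in $Pw_0C'$ and constant on $w_0C'$, where $w_0$ interchanges $X$ and $X^*$, and $C'$ is a compact open subgroup of $N_P(\Q_S)$. The intertwining integral at $S$, evaluated at the identity, is then any vector of the inducing representation that we choose.

It remains to see that the archimedean integral on the weight three vector is finite and nonzero at $s=2$. Embedding $\tau_\infty$ in a principal series places this vector in the minimal principal series with exponents $(s+1,s-1)=(3,1)$. The integral over $N_P(\R)$ factors into three integrals of rank one, for the roots $e_2$, $e_1+e_2$ and $e_1$, with the positive parameters $1$, $4$ and $3$. The first and third are convergent integrals of positive functions, since the weight is trivial on the maximal compact subgroup of $\SO(7,1)^+$. The second is the integral for $\SL(2,\R)$ in weight three, which up to a nonzero constant is
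$$
\int_\R(x+i)^{-4}(x-i)^{-1}\,dx=2\pi i\,(2i)^{-4}\neq0.
$$
This proves (1).

To prove (2), let $W(g)=c_\Theta((1,0,0),g)$. This is the first Fourier coefficient of $\Theta^0$. So $W$ is left invariant under $N_P(\A_f)$, and $h\mapsto W(hg)$ lies in $\sigma_B$. Define $\gamma(n,v)\in\SO(B^{(1)})$ by
$$
\gamma(n,v)(n',u,m')=\big(n'/n,\ u-n'v/n,\ nm'-(u,v)+n'Q(v)/n\big).
$$
It sends $\lambda=(n,v,Q(v)/n)$ to $(1,0,0)$. For $(n,v)\in\Q_S^\times\times(B\otimes\Q_S)$ put
$$
w_\Theta(n,v)(h)=W(h\,\gamma(n,v)),\qquad h\in\SO(B)(\A_f).
$$
Translating $\Theta$ by an element $h$ trivial at $S$ replaces $L$ by $hL$ and does not change $w_\Theta(n,v)$ as a function on lattices. So we may take $h=1$ in \eqref{kerneleq}. Invariance under $U(\Z_p)$ for $p\notin S$ shows that $c_\Theta(\lambda,1)=0$ unless $\lambda\in L^{(1)}$.

Let $\lambda\in L^{(1)}$ be isotropic with $n>0$, and put $c=\cont(\lambda)$. Automorphy gives $c_\Theta(\lambda,1)=W(\gamma(n,v))$, with $\gamma(n,v)$ embedded at all finite places. We have $\gamma(n,v)=\gamma(c,0)\gamma(n/c,v/c)$. For $p\notin S$ the group $\SO(L_p^{(1)})$ is transitive on primitive isotropic vectors. Hence $\gamma(n/c,v/c)\in N_P(\Q_p)\,h_p\,\SO(L_p^{(1)})$ for some $h_p\in\SO(B)(\Q_p)$, and $h_pL_p=(L_\lambda)_p$ by the definition of $L_\lambda$. The element $\gamma(c,0)$ is the diagonal matrix in $\GL(2)$ that acts by $z\mapsto cz$. Its components outside $S$ multiply the spherical Whittaker function by $a_\tau(c)$. (No convention about the central character intervenes, as $\eta(c)a_\tau(c)=a_\tau(c)$.) This is \eqref{kerneleq}.

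Right translation of $\Theta$ by $u\in U(\Q_S)$ multiplies $w_\Theta(n,v)$ by $\psi_S((\lambda,u))$, where $\psi$ is the standard character. This shows that $w_\Theta(n,\cdot)$ has compact support. By Fourier inversion, it also shows that the set of all $w_\Theta$ is closed under multiplication by characteristic functions of compact open sets. By (1), followed by translation by $\gamma(n_0,v_0)^{-1}$, the value of $w_\Theta$ at any given point $(n_0,v_0)$ can be prescribed. So every compactly supported locally constant function occurs.

For (3), note that $\mathcal K_B$ is a unitary quotient of $I_B(\sigma_B,2)$, and hence semisimple. If $p$ is inert, then $\tau_p=1\times\eta$, and Lemma \ref{sigmalemma} gives the assertion. If $p$ splits, the lemma gives the cuspidal support
$$
(\mu_\p\ab^2,\ \mu_\p^{-1}\ab^2,\ \mu_\p\ab,\ \mu_\p,\ \mu_\p\ab^{-1}).
$$
Inverting the second entry, which is conjugation by an element of the full orthogonal group, gives the cuspidal support of the character $\mu_\p\circ\det$ of $\GL(5)$.
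\end{proof}

\section{Proofs of the lemmas for the Paramodular Basis Theorem}\label{lemmasec}
We will twice use the following remark. A generic irreducible representation of $G(\Q_p)$ has a split Bessel functional \cite{RS}. So some vector $v$ has nonzero image in the twisted Jacquet module for a split nondegenerate $T_1$. Averaging $v$ against the character $T_1$ over a large compact subgroup of $U(\Q_p)$ gives a nonzero vector whose image in the $T$-th twisted Jacquet module is zero unless $T$ is close to $T_1$, and hence split. We call this a \emph{split vector}.

\begin{proof}[Proof of Lemma \ref{bessellemma}]
Let $\mathcal F$ be the space of forms in $\pi\cap M_k$ that are spherical outside $S_0$, and write $a(F',T)=c_{F'}(T,1)$. Choose a nonzero $F'\in\mathcal F$ that is a split vector at each prime of $S_0$. By strong approximation, after translating by some ${\rm diag}(1,1,u,u)$ with $u\in\hat\Z^\times$ we have $a(F',T)\neq0$ for some $T$. All primes of $S_0$ split in $K=\Q(\sqrt{-\det T})$. We now improve $T$ without changing $K$. The passage to half-integral weight follows Saha \cite{Sa}.

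Among the pairs $(F',T)$ with $F'\in\mathcal F$, $a(F',T)\neq0$ and field $K$, choose one for which the part of $\det T$ prime to $S_0$ is least. Then $T$ is primitive at each $p\notin S_0$. Indeed, if $T=pT'$ with $T'$ integral at $p$, then the eigenvalue equation for the Hecke operator $T(p)$ expresses $a(F',pT')$ through coefficients of forms in $\mathcal F$ at matrices of determinant $\det T'$ and $p^{-2}\det T'$. These vanish by minimality.

After acting by $\SL(2,\Z)$, we may assume that the entry $m$ of $T$ is prime to $\det T$ outside $S_0$. Every prime $p\notin S_0$ dividing $m$ then splits in $K$, since $-\det T\equiv t^2\pmod p$. Add these primes to $S_0$ to obtain $S_1$, and complete the square over $\Z_{S_1}$. We get a form $F'$ in $\pi\cap M_k$, spherical outside $S_1$, with $a(F',{\rm diag}(n_0,m))\neq0$. By the theta decomposition of its $m$-th Fourier--Jacobi coefficient,
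$$
\sum_nb(n)e(nz),\qquad b(n)=a(F',{\rm diag}(n,m)),
$$
is a cusp form of weight $k-1/2\geq5/2$ whose level is supported on $S_1$.

Write $n_0=n_1j_0^2$ with $j_0$ prime to $S_1$ and $n_1$ square-free outside $S_1$. Rescale $z$ and decompose this form into Hecke eigenforms with character. By Shimura \cite{Sh}, for $j$ prime to $S_1$,
$$
b(n_1j^2)=\sum_ib_iu_i(j),\qquad\sum_{r\geq0}u_i(p^r)x^r=\frac{1-\chi_i(p)\varepsilon(p)p^{k-2}x}{1-\lambda_i(p)x+\chi_i(p)^2p^{2k-3}x^2}.
$$
Here the $u_i$ are multiplicative, the $\chi_i$ are Dirichlet characters, $\varepsilon$ is a quadratic symbol independent of $i$, and the $\lambda_i(p)$ are the eigenvalues of a cusp form of weight $2k-2$. We may assume that the $u_i$ are distinct. Not all $b_i$ vanish, since $b(n_0)\neq0$.

Let $\mathcal P$ be the set of primes outside $S_1$ that split in $E$ or in $K$. We claim that distinct $u_i$ and $u_{i'}$ have different Euler factors at infinitely many primes of $\mathcal P$. Suppose not. By Deligne's bound the fractions above are in lowest terms. So $\chi_i=\chi_{i'}$ on a set of primes of density $3/4$, and hence everywhere. The Galois representations $\rho_i$ and $\rho_{i'}$ become isomorphic over $E$ and over $K$. If they were not isomorphic, we would have $\rho_{i'}\cong\rho_i\otimes\eta\cong\rho_i\otimes\eta_K$, where $\eta_K$ is the character of $K$. Then $\rho_i$ would be induced from a real quadratic field, which is impossible in weight at least two. So $u_i=u_{i'}$, proving the claim.

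It follows that the $u_i$ are linearly independent on the integers composed of primes in $\mathcal P$. To isolate $u_i$, choose for each $i'\neq i$ a different prime of $\mathcal P$, and a linear functional on the local sequences at that prime that kills $u_{i'}$ but not $u_i$. Hence $b(n_1j^2)\neq0$ for some such integer $j$. The primes outside $S_1$ dividing $n_1$ ramify in $K$. So $T={\rm diag}(n_1j^2,m)$ is unimodular at every doubly inert prime $p$, and there the torus $K_p^\times/\Q_p^\times$ stabilizing $T$ lies in $G(\Z_p)$. Any character occurring in the nonzero function $t\mapsto c_{F'}(T,t)$ on this torus can serve as $\beta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{toriclemma}]
Let $B=E\oplus E\oplus E$ with the sum of the norm forms. It is admissible, and $K$ embeds in it by the Hasse--Minkowski theorem. Use the notation of Section \ref{autsec}, with $\xi$ unramified outside $S_0$. The even Clifford algebra of the plane $K$ is the field $K$, and its action makes $\mathcal Y$ a hermitian plane for $EK/K'$, where $K'$ is the real quadratic subfield of $EK$. This gives a dual pair $(U_1,U_2)$ of unitary groups over $K'$, in one and two variables, inside $\UU(\mathcal Y)$.

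The map $(t,z)\mapsto t/z$ identifies the torus $\{(t,z)\in K^\times\times E^\times:\Nm t=\Nm z\}/\mathbb G_m$ with $U_1$. Define $\chi(t/z)=\alpha(z)\beta(t)^{-1}$. By class field theory, every $t\in\A_K^\times$ with $\eta(\Nm t)=1$ has norm in $\Nm\A_E^\times$ after multiplication by an element of $K^\times$. Therefore, for $u\in U_2(\A)$, the integral of $\phi_\Psi(tu)\beta(t)^{-1}$ over $t$ is a positive multiple of
$$
\int_{U_1(\Q)\backslash U_1(\A)}\theta_\Psi(yu)\chi(y)\,dy.
$$
Up to a character of $U_2$, this is a theta lift from $U_1$ to the anisotropic group $U_2$. By the nonvanishing theorem of \cite{GQT}, in the case where the dimensions differ by one, the lift is nonzero if all local lifts are nonzero and a certain Hecke $L$-function of $EK$ is finite and nonzero at $1$.

At infinity the relevant isotypic subspace is the line of the Gaussian, because $\beta_\infty=1$. The Hecke character is unitary with infinity type $(z/\bar z)^{\pm1}$ at both places, so the condition on the $L$-function holds. At a finite place the local lift is nonzero if $U_2$ is quasi-split, and we check that this is always so. If $p$ splits in $E$ or $K$, then $EK/K'$ splits above $p$. For other $p$ we use that the derived group of $U_2$ is ${\rm Spin}(K^\perp)$. If $p$ is doubly inert, then $K_p^\perp\cong E_p\oplus E_p$ is split. If $p$ is inert in $E$ and ramified in $K$, then $K_p^\perp$ has non-square discriminant and is quasi-split. Thus the integral in the lemma is nonzero for some $\phi_\Psi$, with $\Psi$ a pure tensor.

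Let $p$ be doubly inert. Then $\chi_p=1$, and $\mathcal Y_p$ is the sum of two split hermitian planes, the eigenspaces of $K_p$. So $\mathcal Y_p$ contains a lattice that is self-dual for $\psi_p$ and $\delta$ and is stable under $U_1(\Q_p)$. The associated vector of $\omega_p$ is fixed by the stabilizer of the lattice. The $U_1(\Q_p)$-invariants of $\omega_p$ form an irreducible representation of $U_2(\Q_p)$, so they are spanned by vectors of this kind. Almost all $\Psi_p$ are already of this kind, and we may therefore assume that $\Psi_p$ is so for every doubly inert $p$. Then $\phi_\Psi$ is fixed by a hyperspecial subgroup of $\SO(B)(\Q_p)$ containing $\SO(K)(\Q_p)$. This subgroup is the stabilizer of a self-dual lattice $L_p$. As $L_p$ is stable under $-1\in\SO(K)$ and $p$ is odd, $L_p\cap K_p$ is self-dual, and so it is the ring of integers of $K_p$.

At almost all other primes the same properties hold for the localization of a fixed global lattice. We put the remaining primes into $S$.
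\end{proof}

For $t\in K^\times$ let $\gamma_t$ be the similitude of $K^{(2)}$ that acts by $\Nm t$ on $X$, by $t$ on $K$, and by $1$ on $X^*$. It normalizes $N_P$ and centralizes the Levi subgroup. So $(t\cdot f)(g)=f(\gamma_t^{-1}g\gamma_t)$ defines an action of $K_p^\times$ on $I_p$. The resulting representation of $G_K(\Q_p)\rtimes K_p^\times$ is, up to a character, the pullback of a unitarily induced representation of $\GSO(K^{(2)})(\Q_p)$.

\begin{lemma}\label{irredlemma}
If $p$ splits in $E$, then $\mu_\p$ has infinite order and $I_p$ is irreducible under $G_K(\Q_p)$. For every $p\in S$, the space $I_p$ is irreducible under $G_K(\Q_p)\rtimes K_p^\times$.
\end{lemma}
\begin{proof}
We use the following consequence of Harish-Chandra's commuting algebra theorem \cite{Si}. A unitary principal series is irreducible if the stabilizer of the character in the Weyl group is trivial, or is generated by one reflection for which the principal series of the corresponding Levi subgroup of rank one is irreducible.

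Let $p$ split in $E$, and let $a\in E^\times$ generate a power of $\p$. Then $\mu_\p(a)$ is a root of unity times $(a/\bar a)^{\pm1}$, so it has infinite order. As $\beta_p$ has finite order, the stabilizer of $\mu_\p\otimes\mu_\p^{-1}\otimes\beta_p$ is generated by the reflection in $e_1+e_2$. Its Levi subgroup is $\GL(2)\times\SO(K)$, so $I_p$ is irreducible.

If $p$ splits in $K$, then the similitude group is a quotient of $\GL(4)\times\GL(1)$, for which induction from tempered representations is irreducible.

Any other $p\in S$ is inert in $E$, ramified in $K$, and outside $S_0$. Then $\tau_p=1\times\eta$. Since $\eta_p\neq1$, the stabilizer of the inducing character of the similitude group consists of sign changes. Changing both signs multiplies the character by $\eta\circ\Nm$, which is nontrivial on $K_p^\times$. So the stabilizer is trivial or generated by one sign change. Its Levi subgroup is a quotient of the product of $\GL(2,K_p)$ and a torus, and the criterion applies.
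\end{proof}

\begin{proof}[Proof of Lemma \ref{swlemma}]
Let $J=\{f\in I_S:\Eis(f)\in\mathcal R\}$. We first show that $J$ contains a vector with $\Eis(f)\neq0$, and then use similitudes to show that $J=I_S$.

Take $\phi$ from Lemma \ref{toriclemma} and $\Theta$ from part (1) of the Kernel Theorem, and let $\Phi=\Theta|_{G_K}$. Then $\Phi^0$ is a finite sum of vectors $f_{\beta'}\in I_K(\beta',0)$, spherical outside $S$, and $f_\beta\neq0$. The constant term of $\Phi$ along the other maximal parabolic subgroup is zero. By Franke's theorem that automorphic forms are derivatives of Eisenstein series \cite{Fr}, $\Phi$ is a cusp form plus the constant Laurent coefficients at $s=0$ of series $\Eis(f(s),s)$, where $f(s)$ is a meromorphic germ of sections of some $I_K(\beta',s)$. By the functional equation we may assume that $M(-s)f(-s)=f(s)$. Write $f(s)=\sum_if_is^iH^s$, where $H$ is the function $|\det|$ extended to $G_K(\A)$ by the Iwasawa decomposition. The contribution to $\Phi^0$ is $2\sum_{i\geq0}f_{-i}(\log H)^i/i!$. Since $\Phi^0$ has no logarithmic terms, $f(s)$ is holomorphic. Hence
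$$
\Phi=\Phi_{\rm cusp}+\tfrac12\sum_{\beta'}\Eis(f_{\beta'},0),
$$
and $\Eis(f_{\beta'},0)$ has constant term $2f_{\beta'}$.

No cuspidal representation $\sigma$ of $G_K(\A)$ has the Satake parameters of $I$ at almost all primes. For such a $\sigma$ we would have $L^S(s,\tau\times\sigma)=L^S(s,\tau\times\tau)^2L^S(s,\tau\times{\rm AI}(\beta))$, after enlarging $S$. Then \eqref{gkeq} would have a double pole at $s=1$. Local intertwining operators do not vanish identically at any point, so the Eisenstein series on $\SO(6,4)$ induced from $\tau\otimes\sigma$ would have a multiple pole there, which is impossible.

Suppose that $I_K(\beta',0)$ has the Satake parameters of $I$ outside $S$. At a prime split in $EK$ the parameter is $(\mu(\p),\mu(\p)^{-1},\beta'(\mathfrak q))$, where $\mathfrak q$ is a prime of $K$ above $p$. It is determined up to permutations and an even number of inversions. As $\mu(\p)$ has infinite order, this forces $\beta'(\mathfrak q)=\beta(\mathfrak q)$. So $\beta'$ is $\beta$ or $\beta\cdot\eta\circ\Nm$. Since $\eta$ is odd, there is $p\in S_0$ with $\eta_p(-1)=-1$. The central element $-1\in G_K(\Q_p)$ acts on $I_K(\beta',0)$ by $\eta_p(-1)\beta'_p(x_0)$. As $-d$ is a square in $\Q_p$, we have $\eta_p(\Nm x_0)=-1$, so this element separates the two characters. Thus Hecke operators and a central element isolate the term $\Eis(f_\beta,0)$ of $\Phi$. Since $\mathcal R$ is stable under $G_K(\A_f)$, this nonzero term lies in $\mathcal R$.

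Now let $\mathcal G=G_K(\Q_S)\rtimes(K\otimes\Q_S)^\times$, and let $\mathcal G^+$ be the kernel of $\prod_{p\in S}\eta_p(\Nm t_p)$. It has index two, because the primes ramified in $E$ lie in $S$ and split in $K$. We claim that $J$ is stable under $\mathcal G^+$. It is clearly stable under $G_K(\Q_S)$.

Let $t\in K^\times$, let $B=K\oplus K^\perp$ be admissible, and let $B'$ be obtained by multiplying the form on $K^\perp$ by $\Nm t$. Then $\gamma_t\oplus1$ is a similitude $B^{(2)}\to B'^{(2)}$ that respects $P$ and its Levi subgroup. It therefore carries $\mathcal K_B$ to $\mathcal K_{B'}$. So $\mathcal R$ is stable under $\Phi\mapsto\Phi(\gamma_t^{-1}Z,\gamma_t^{-1}g\gamma_t)$. For $f\in I$ this map sends $\Eis(f,0)$ to a nonzero multiple of $\Eis(t\cdot f,0)$, where $t$ acts at all finite places.

Let $f\in J$ and $(t_p)\in\mathcal G^+$. By Dirichlet's theorem for ray classes, there is $t\in K^\times$ so close to $(t_p)$ that it has the same effect on $f$, and whose divisor outside $S$ is one prime of degree one, above a rational prime $q$. The product formula gives $\eta_q(q)=1$, so $q$ splits in $E$. The element $t$ fixes the spherical vectors outside $S\cup\{q\}$. By Lemma \ref{irredlemma}, $I_q$ is irreducible, so the action of $G_K(\Q_q)$ restores the spherical vector at $q$. Hence $(t_p)\cdot f\in J$, proving the claim.

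Finally consider the involution of $I_S$ induced by $M(0)$. It commutes with $G_K(\Q_S)$. Conjugation by $\gamma_t$ multiplies $w_0$ by the scalar matrix $(\Nm t)^{\pm1}$ in $\GL(2)$, on which $\tau$ acts by $\eta(\Nm t)$. The modulus character cancels against the change of variables in $N_P$. Hence
$$
M(0)\,t=\eta(\Nm t)\,t\,M(0),\qquad t\in(K\otimes\Q_S)^\times.
$$
So the eigenspaces $I_S^+$ and $I_S^-$ of $M(0)$ are stable under $\mathcal G^+$ and are interchanged by its other coset. By Lemma \ref{irredlemma}, $\mathcal G$ acts irreducibly on $I_S$, and therefore $\mathcal G^+$ acts irreducibly on $I_S^+$. By the functional equation $\Eis$ vanishes on $I_S^-$, so $J\supset I_S^-$. By the first part of the proof $J\neq I_S^-$. Hence $J=I_S$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{furusawalemma}]
The operator $D$ is given by an element of the enveloping algebra of $G_K(\R)$, followed by restriction to $G$. Let $f'$ be the result of applying this element to $f\otimes f^S$. For $F'\in\pi\cap M_k$ put
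$$
Z(s)=\int_{G(\Q)\backslash G(\A)}\Eis(f'H^s,s)(g)\,\overline{F'(g)}\,dg.
$$
Then $Z(0)$ is the inner product of $D\,\Eis(f)$ with $F'$. Through the inclusion of $\GSpin(K^{(2)})$ in $\GU(2,2)$, this is Furusawa's integral \cite{Fu}; see also \cite{PSS}. We recall his result. Let $T_0={\rm diag}(1,d)$, let $R$ be its Bessel subgroup, and let $\gamma_0=\gamma(1,x_0)$, which represents the open orbit of $G$ on $P\backslash G_K$. For large ${\rm Re}\,s$,
$$
Z(s)=\int_{R(\A)\backslash G(\A)}W_{f'}(\gamma_0g)\,H(\gamma_0g)^s\,\overline{\mathcal B_{F'}(g)}\,dg,
$$
where $W_{f'}$ is the Whittaker coefficient along $\GL(2)$ and $\mathcal B_{F'}$ is the $(K,\beta)$-Bessel function. The integral is Eulerian. For $p\notin S$ the spherical Bessel function is nonzero at the identity \cite{Su}, and the local factor for normalized spherical data is
$$
\frac{L(s+1/2,\Pi_p\times\tau_p)}{L(s+1,\tau_p\times{\rm AI}(\beta_p))\,L(2s+1,\eta_p)}.
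$$
The product of these factors is finite and nonzero at $s=0$. For the numerator this follows from the hypothesis and temperedness. For the denominator it holds because $\tau\not\cong{\rm AI}(\beta)$ and $\eta\neq1$.

Let $p\in S$. The stabilizer in $G$ of the point $P\gamma_0$ is $\GL(1)R$, and it maps onto the mirabolic subgroup of $\GL(2)$. The Kirillov model of $\tau_p$ contains all compactly supported locally constant functions. So the sections supported on the open orbit realize, as $W_{f'}(\gamma_0g)$, every smooth function with the appropriate equivariance under $R(\Q_p)$ and compact support modulo $R(\Q_p)$. We choose $F'$ with $\mathcal B_{F'}(1)\neq0$ and a section with small support. The local integral at $p$ is then entire and nowhere zero.

At infinity the Whittaker function of the weight three vector, translated by $\gamma_0$, is the exponential with index $(1,x_0,d)$. By \eqref{Deq}, $D$ takes it to $\mathcal C(1,d)e(\tr(T_0Z))$, and $\mathcal C(1,d)\neq0$. Moreover $H(\gamma_0Z)=\det Y/\tr(T_0Y)$, where $Y={\rm Im}\,Z$. So the local integral is a nonzero multiple of
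$$
\int_{Y>0}e^{-4\pi\,\tr(T_0Y)}(\det Y)^{k-3+s}\,\tr(T_0Y)^{-s}\,dY.
$$
This converges for ${\rm Re}\,s>-1$ and is positive at $s=0$. Hence $Z(0)\neq0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cmlemma}]
Let $G'$ be the form of $\SO(5)$ over $\Q$ that has signature $(4,1)$ and is split at all primes except $\ell$. It has $\Q$-rank one. The unipotent radical $U'$ of a rational parabolic subgroup is a definite ternary space. The parameter of $\Pi_\ell$ has odd conductor, so it is not of the form $\rho\oplus\rho^\vee$, and its packet on $G'(\Q_\ell)$ is not empty. As $\Pi$ is cuspidal, the multiplicity formula \cite{Is} shows that every member of the global packet of $\Pi$ on $G'$ is discrete. Choose a member $\pi'$ with $\pi'_p\cong\pi_p$ for $p\neq\ell$. Its component $\pi'_\infty$ is the discrete series with infinitesimal character $(k-3/2,1/2)$, so $\pi'$ is cuspidal. We will find a nonzero Bessel period of $\pi'$ whose character has weight $\pm1$ on $\SO(2,\R)$.

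Let $P_1,P_2,P_3$ be an orthonormal basis of the Lie algebra of $U'(\R)$. Let $J_1,J_2,J_3$ be the infinitesimal rotations about these axes in the Levi subgroup. Put $\Omega=\sum P_iJ_i$ and $\Delta=\sum P_i^2$. Consider a Bessel functional with frequency $T\in\R^3$ and weight $a$ on the stabilizer of $T$. Composing with $\Omega$ multiplies it by $\pm a|T|$, and composing with $\Delta$ multiplies it by $-|T|^2$. So, if $T\neq0$ and $a\neq\pm1$, it kills every vector $v$ with $(\Omega^2+\Delta)v=0$.

We claim that $\pi'_\infty$ has a nonzero smooth vector of this kind. By the structure of the principal series of $\SO(4,1)$ \cite[VI.4]{BW}, $\pi'_\infty$ is a submodule of a principal series $I'$ induced from the representation of $\SO(3)$ of dimension $2k-3$. The quotient $I'/\pi'_\infty$ is a subquotient of a principal series induced from a character. On functions on the big cell $U'(\R)$, the Fourier transform turns $\Omega$ into multiplication by a diagonalizable matrix with eigenvalues $a|T|$, where $a$ runs over the weights of the inducing representation. In particular $\Omega$ is zero on a principal series induced from a character. Hence $\Omega I'\subset\pi'_\infty$. For a suitable $v_0\in I'$ with compact support in the big cell,
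$$
v=\Omega\prod_{a=2}^{k-2}(\Omega^2+a^2\Delta)\,v_0
$$
is nonzero, since the weight $1$ occurs. It lies in $\pi'_\infty$ and is killed by $\Omega^2+\Delta$. This proves the claim.

Take a nonzero form in $\pi'$ with component $v$ at infinity and a split vector at each $p\neq\ell$ dividing $N$. By weak approximation it is nonzero at a point that is trivial at these places. Being cuspidal, it has at this point a nonzero Fourier coefficient along $U'$ with frequency $T\neq0$. The connected stabilizer of $T$ is $E^\times/\Q^\times$ for an imaginary quadratic field $E$. Expanding along this torus gives a character $\mu$ with nonzero Bessel period. By our choice of vectors, $\mu_\infty(z)=(z/\bar z)^{\pm1}$, and the primes $p\neq\ell$ dividing $N$ split in $E$.

By Furusawa and Morimoto \cite[Theorem 1.1]{FM}, a tempered cuspidal representation of $G'(\A)$ with a nonzero $(E,\mu)$-Bessel period satisfies $L(1/2,\pi'\times{\rm AI}(\mu))\neq0$. This value is $L(1/2,\Pi\times\tau)$.
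\end{proof}

\end{document}
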